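\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\sD}{\mathscr D}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sW}{\mathscr W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Divisors of arbitrary polynomials]
{Divisors of arbitrary polynomials in an extended range}
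\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any integer polynomial of degree at least $2$, and let
$H_F(x,y,z)$ count the $n\le x$ for which $F(n)$ has a divisor in $(y,z]$,
where $y+y/\log^Cy\le z\le y^2$. Ford and Qian found the order of
$H_F(x,y,z)$ when $F$ is irreducible and $y\le x^{1-\delta}$. We find it for
every $F$, reducible or not, uniformly for $z\le x(\log x)^{0.91}$. The lower
bound is proved as far as $y\le x^{1+c}$, with $c=c(F)>0$. For irreducible
quadratics we obtain the order of $H_F(x,y,2y)$ in the whole conjectured range
$y\le x^{2-\delta}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\ZZ[t]$ have degree $g\ge2$. Write
\[
F=F_0F_1^{\alpha_1}\cdots F_r^{\alpha_r},\qquad \kappa=\alpha_1+\cdots+\alpha_r,
\]
where $F_0\in\ZZ$ and $F_1,\dots,F_r$ are distinct primitive irreducible
polynomials with positive leading coefficients. Our subject is the number
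$H_F(x,y,z)$ of positive integers $n\le x$ such that some divisor of $F(n)$
lies in $(y,z]$. The analogous count for the polynomial $t$ is written
$H(x,y,z)$. Its order is known in all ranges by work of Ford \cite{Ford}. For
example, for fixed $\lambda>1$ and large $y\le\sqrt x$,
\begin{equation}\label{ford}
H(x,y,\lambda y)\asymp_\lambda\frac{x}{(\log y)^{\cE}(\log\log y)^{3/2}},
\qquad \cE=1-\frac{1+\log\log2}{\log2}=0.08607\ldots.
\end{equation}
The function $H_F$ arose in work of Erd\H os and Schinzel \cite{ES} on the
largest prime factor of $\prod_{n\le x}F(n)$, and was studied systematically by
Tenenbaum \cite{T1,T2}. Fix $0<\delta<1/2$ and $C>1$. We always assume that
\begin{equation}\label{range}
y\ge y_0(F,\delta,C),\qquad y+y/\log^Cy\le z\le y^2,
\end{equation}
with $y_0$ sufficiently large. Ford and Qian \cite[Theorem 1]{FQ} proved the
following.

\medskip
\noindent{\bf Theorem FQ.} {\it If $F$ is irreducible and $y\le x^{1-\delta}$,
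then $H_F(x,y,z)\asymp H(x,y,z)$.}
\medskip

They conjectured that $H_F(x,y,2y)$ keeps the order \eqref{ford} for larger
$y$, perhaps up to $x^{g-\delta}$. At $y=x/2$, Tenenbaum \cite{T2} had obtained
the lower bound $x(\log x)^{1-\log4+o(1)}$. Recently Hu \cite{Hu} and Lee
\cite{Lee} obtained a power gain in the problem of the largest prime factor for
irreducible polynomials of any degree. In the course of this, Lee
\cite[Proposition 2.1]{Lee} showed that a positive proportion of the values
$F(n)$, $x<n\le2x$, have a divisor in a certain long interval
$[x^{1+\eps},x^{1+2\eps})$.

To describe what is known for reducible polynomials, put
\[
z=e^\eta y,\qquad \eta=(\log y)^{-\beta},\qquad
\gamma(t)=\sum_{j=1}^r\big((\alpha_j+1)^t-1\big),\qquad \beta_0=\gamma'(0)-1,
\]
and let $s$ be the point of $[0,1]$ at which $\gamma(s)-(1+\beta)s$ is least.
Define
\begin{equation}\label{hdef}
h_F(y,z)=
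\begin{cases}
\displaystyle\lim_{x\to\infty}H(x,y,z)/x&\text{if }\kappa=1,\\[2mm]
\displaystyle\frac{(\log y)^{\gamma(s)-(1+\beta)s}}{1+s(1-s)\sqrt{\log\log y}}
&\text{if }\kappa\ge2.
\end{cases}
\end{equation}
When $\kappa\ge2$ we have $\beta_0\ge\log3-1>0.09$. In this case $h_F=1$ for
$\beta\le\beta_0$, and $h_F=\eta(\log y)^{\kappa-1}$ for
$\beta\ge\gamma'(1)-1$. The exponent in \eqref{hdef} is due to Tenenbaum
\cite{T1}. For $y\le x^{1-\delta}$ and $z\le2y$, his estimates give
$H_F(x,y,z)=xh_F(y,z)(\log y)^{o(1)}$. They also give $H_F(x,y,z)\asymp x$ when
$\kappa\ge2$ and $\beta\le\beta_0-\delta$.

We remove the hypothesis of irreducibility from Theorem FQ, and at the same
time extend its range past $y=x$.

\begin{theorem}\label{main}
Let $F\in\ZZ[t]$ be any polynomial of degree $g\ge2$. There is $c=c(F)>0$ such
that the following hold uniformly in the range \eqref{range}.

{\rm(i)} If $z\le x(\log x)^{1-\cE-\delta}$, then $H_F(x,y,z)\ll xh_F(y,z)$.

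{\rm(ii)} If $y\le x^{1+c}$, then
$H_F(x,y,z)-H_F((1-\delta)x,y,z)\gg xh_F(y,z)$.
\end{theorem}

The upper bound is trivial for $z\ge y^{1+\delta}$, where $h_F\asymp1$. So the
whole range of Theorem FQ is covered. Both parts are false for linear $F$.
Passing to complementary divisors gives the next result.

\begin{corollary}\label{cor}
Let $F$ be irreducible of degree $g\ge2$, and let $y_0\le y\le x^{g-\delta}$.
Then
\[
H_F(x,y,2y)\asymp\frac{x}{(\log y)^{\cE}(\log\log y)^{3/2}}
\]
whenever $\min(y,x^g/y)\le x(\log x)^{1-\cE-\delta}$. The lower bound holds
whenever $\min(y,x^g/y)\le x^{1+c/2}$. In particular, the conjecture of Ford
and Qian holds in its full range when $g=2$.
\end{corollary}

For larger $y$ we prove the upper bound on average.

\begin{theorem}\label{average}
For any $F$ of degree $g\ge2$, large $x$ and $(\log x)^{-C}\le\eta\le1$,
\[
\int_x^{x^g}\frac{H_F(x,y,e^\eta y)}{x\,h_F(y,e^\eta y)}\,\frac{dy}{y}\ll\log x.
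\]
\end{theorem}

Thus Theorem \ref{main}(ii) is sharp up to a constant factor, apart from a set
of $y\in[x,x^{1+c}]$ of arbitrarily small relative logarithmic measure. We do
not prove the full conjecture for $g\ge3$. The upper bound at $y=x\log x$ would
already imply that only $o(y/\log y)$ primes $p\in(y,2y]$ admit a root of $F$
modulo $p$ in $[1,y/\log y]$. Our method gives no information about prime
moduli.

As in \cite{Ford,FQ}, we compare $H_F$ with the mean of a function $L$ that
measures how widely divisors are spread. This requires sieving $F(n)/d$ when
$d$ may exceed $x$. Section \ref{sec:bilinear} contains the estimate that
allows it. Its proof uses the same parametrization of roots and the same
differencing as Lee's \cite{Lee}, but it applies to any modulus with one prime
factor between a power of $\log x$ and a small power of $x$. The lower bound is
proved in Section \ref{sec:lower}, and the upper bound in Sections
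\ref{sec:upper1} and \ref{sec:upper2}. For reducible $F$ we must also determine
the mean of $L$, and treat separately the divisors that contain most of a
linear factor of $F$.

\section{Preliminaries}

\subsection{Notation}
The letters $p,q$ denote primes, and $P^+(n)$, $P^-(n)$ are the largest and
smallest prime factors of $n$, with $P^+(1)=1$ and $P^-(1)=\infty$. We write
$e(t)=e^{2\pi it}$ and $T=\log\log y$. Implied constants may depend on
$F,\delta,C$, and we may suppose that $C>\beta_0$. The constants $c_i,K_i$
depend only on $F$ unless we say otherwise. Put
\[
Y=y^{c_2},\qquad c_2=1/(400\kappa g).
\]

Let $G=F_1\cdots F_r$, and let $\rho_j(p)$ be the number of roots of $F_j$
modulo $p$. Fix $D>2g$ so that no prime $p>D$ divides the leading coefficient
of $F$ or the discriminant of $G$. The prime ideal theorem gives constants
$C_j$ and $c'>0$ with
\begin{equation}\label{pit}
\sum_{p\le w}\frac{\rho_j(p)}p=\log\log w+C_j+O\big(e^{-c'\sqrt{\log w}}\big).
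\end{equation}

Let $A_w(n)$ be the largest divisor of $F(n)$ composed of primes $\le w$. Let
$\mathbf n$ be a Haar-random element of $\prod_p\ZZ_p$, let $\nu_p$ be the
$p$-adic valuation of $F(\mathbf n)$, and put $A_w=\prod_{p\le w}p^{\nu_p}$.
The $\nu_p$ are independent, and $\PP(p^k\mid G(\mathbf n))\ll p^{-k}$ by
Hensel's lemma. A prime $p>D$ divides at most one $F_j(\mathbf n)$, and
$\PP(p^k\mid F_j(\mathbf n))=\rho_j(p)p^{-k}$ for $k\ge1$. Hence, for $|t|\le2$
and $2\le w\le w'$,
\begin{equation}\label{moments}
\EE\,\tau(A_{w'}/A_w)^t\asymp\Big(\frac{\log w'}{\log w}\Big)^{\gamma(t)},
\qquad \EE\,\tau(A_w)^t\asymp(\log w)^{\gamma(t)}.
\end{equation}
Note that $\gamma(1)=\kappa$. We write $\PP(\cA)$ for the density of a periodic
set $\cA\subset\ZZ$.

Following \cite{Ford}, put
\[
\sL(a)=\bigcup_{d\mid a}[\log d-\eta,\log d),\qquad
L(a)=\operatorname{meas}\sL(a),\qquad S(w)=\EE\,L(A_w).
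\]
Thus $\log(y/m)\in\sL(a)$ exactly when $y<dm\le z$ for some $d\mid a$. The set
$\sL(a)$ has at most $a$ components, each of length at least $\eta$, and
\[
\eta\le L(a)\le\min(\eta\tau(a),\ \eta+\log a),\qquad
L(a)\le L(ab)\le\tau(b)L(a).
\]

\subsection{Background lemmata}
For $w\ge D$ and $P^+(a)\le w^2$, let $\cA(a,w)$ be the set of $n$ such that
$a\mid F(n)$ and $F(n)/a$ is coprime to $a$ and to every prime $p\le w$. Its
density is $\asymp\PP(A_{w^2}=a)$. If $P^+(a)\le w$, it is the set on which
$A_w(n)=a$. The first lemma is a form of \cite[Lemma 3.4]{T1} that retains the
remainder terms.

\begin{lemma}\label{sieve}
There is $K_0\ge1$ with the following properties. Let $\cA$ be $\cA(a,w)$, or
its intersection with a residue class modulo $a$.

{\rm(i)} There are functions $\theta^-\le1_{\cA}\le\theta^+$, with mean values
$\asymp\PP(\cA)$, that are linear combinations of indicators of residue
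classes. The moduli are composed of primes that divide $a$ or are $\le w$. The
moduli, and the sum of the absolute values of the coefficients, are at most
$(aw)^{K_0}$.

{\rm(ii)} If $(k,a)=1$, $P^-(k)>w$, and $\cI$ is an interval of length at least
$k(aw)^{K_0}$, then each class modulo $k$ contains $\asymp|\cI|\PP(\cA)/k$
elements of $\cI\cap\cA$.
\end{lemma}

\begin{proof}
The conditions at the primes $p\mid a$ and $p\le D$ define a union of classes
modulo $a^2\prod_{p\le D}p$. Multiply its indicator by the upper and lower
bound sieves, of level $w^{O(1)}$, that the fundamental lemma
\cite[Lemma 6.3]{IK} provides for the remaining primes $p\le w$. This proves
(i). Since $\PP(\cA)$ is zero or $\gg a^{-2}(\log w)^{-r}$, (ii) follows after
increasing $K_0$.
\end{proof}

Let $\sM$ be the class of positive arithmetic functions $\Psi$ such that
$1/\tau(b)\le\Psi(ab)/\Psi(a)\le\tau(b)$ whenever $(a,b)=1$. It contains $\tau$
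and $L$.

\begin{lemma}\label{class}
Uniformly for $\Psi\in\sM$:

{\rm(i)} if $2\le w\le w'$, then $\EE\Psi(A_{w'})/\EE\Psi(A_w)$ and its
reciprocal are $\ll(\log w'/\log w)^\kappa$;

{\rm(ii)} if $K>0$ and $w\ge w_0(K,F)$, then
$\EE\,\Psi(A_w)A_w^{K/\log w}\ll_K\EE\Psi(A_w)$.
\end{lemma}

\begin{proof}
Part (i) follows from independence, \eqref{moments} and
$\EE(1/\tau)\ge1/\EE\tau$. For (ii), put $\lambda=K/\log w$. Take $p\le w$, let
$\EE_p$ denote the average over $\nu_p$ alone, and put $b=A_w/p^{\nu_p}$. Then
\[
\EE_p\Psi(A_w)(p^{\lambda\nu_p}-1)
\le\Psi(b)\,\EE(\nu_p+1)(p^{\lambda\nu_p}-1)
\ll_K\frac{\lambda\log p}p\Psi(b)\ll\frac{\lambda\log p}p\EE_p\Psi(A_w).
\]
We may therefore remove the factors $p^{\lambda\nu_p}$ one at a time, at a
total cost of $\prod_{p\le w}(1+O_K(\lambda(\log p)/p))\ll_K1$.
\end{proof}

\begin{lemma}\label{growth}
There are constants $K_1$ and $\sigma=\sigma(F)>0$ such that, for large $w$:

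{\rm(i)} $\EE\,L(A_w)1_{A_w\le w^{K_1}}\ge0.9\,S(w)$;

{\rm(ii)} if $e^\eta\le w\le w'$, then $S(w)\ll(\log w/\log w')^\sigma S(w')$.
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{class}(ii) and Markov's inequality. For a
large constant $K$, with probability at least $0.9$ some prime
$p\in(w^{K_1+1},w^K]$ divides $F(\mathbf n)$. If also $A_w\le w^{K_1}$ and
$e^\eta\le w$, then $\sL(A_w)$ is disjoint from its translate by $\log p$.
Hence $S(w^K)\ge2(0.9)^2S(w)$. Since $S$ is nondecreasing, (ii) follows by
iteration.
\end{proof}

For reducible $F$ we use a change of measure. Let $\PP_s$ be the measure under
which the $\nu_p$ are independent and $\PP_s(\nu_p=k)$ is proportional to
$(k+1)^s\PP(\nu_p=k)$. Put
\[
Z_w(b)=\log\frac{\eta\,\#\{d\mid b:P^+(d)\le w\}}{\log w},\qquad Z_w=Z_w(A_w).
\]
By \eqref{moments}, for every nonnegative function $\Psi$,
\begin{equation}\label{tilt}
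\EE\Psi(A_w)\asymp\eta^s(\log w)^{\gamma(s)-s}\,\EE_s\,e^{-sZ_w}\Psi(A_w).
\end{equation}

\begin{lemma}\label{BE}
Let $2\le w\le w'$ and $U=\log(\log w'/\log w)\ge1$. Under $\PP_s$, the
distribution function of $\log\tau(A_{w'}/A_w)$ is within $O(U^{-1/2})$ of the
normal one with mean $\gamma'(s)U$ and variance $\gamma''(s)U$. In particular,
for large $w$, the $\PP_s$-probability that $Z_w$ lies in a given interval of
length $1$ is $\ll(\log\log w)^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{pit}, the independent variables $\log(\nu_p+1)$, $w<p\le w'$, have
total mean $\gamma'(s)U+O(1)$, total variance $\gamma''(s)U+O(1)$, and total
third absolute moment $O(U)$. Apply the Berry--Esseen theorem.
\end{proof}

\section{Roots of congruences to large moduli}\label{sec:bilinear}

For a residue class $\fc$ of modulus $k$, put
$E(\fc)=\#\{1\le n\le x:n\in\fc\}-x/k$. Then $|E(\fc)|\le1$, so the trivial
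bound in the next proposition is $O(MN)$.

\begin{proposition}\label{bilinear}
Fix $A\ge1$, and let $f$ be one of $F_1,\dots,F_r$. Let $M$ be large,
$(\log M)^{10}\le N\le M^{1/(10g)}$ and $x\le M^A$. Let $\fc$ be a class of
modulus $k\le M^A$. Let $\cP$ be a set of primes in $(N,2N]$ not dividing $k$,
each with an integer $r_p$. If $f$ is linear, assume that $p\nmid f(r_p)$.
Then, for some $c_1=c_1(F,A)\in(0,1)$,
\[
\sum_{(m,v)}\max_{\cJ}\bigg|\sum_{\substack{p\in\cP\cap\cJ\\p\nmid m}}
E\big(\fc\cap(v\bmod m)\cap(r_p\bmod p)\big)\bigg|\ll_AMN^{1-c_1}.
\]
Here $m\le M$ is squarefree with $P^-(m)>D$ and $(m,k)=1$, $v$ runs over the
roots of $f$ modulo $m$, and $\cJ$ runs over intervals.
\end{proposition}

A \emph{phase modulo $p$} is a function $\phi$ on $\ZZ$ with
$\phi(a)=e(U(a)\overline{P(a)}/p)$ if $p\nmid P(a)$, and $\phi(a)=0$ otherwise.
Here $U,P\in\mathbb F_p[X]$, $U\ne0$ and $\deg U<\deg P\le g$, and the bar
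denotes the inverse modulo $p$. The complex conjugate of a phase is a phase.
The next lemma is an instance of the $q$-analogue of van der Corput's method
\cite{HB}; compare \cite[Lemmas 3.3 and 3.4]{Lee}.

\begin{lemma}\label{vdc}
Fix $t\ge1$ and let $B$ be large. Let $Q_0\in[B^{1/8},B^{1/4}]$ be squarefree
with $P^-(Q_0)>\log B$, and let $\Phi_0=\prod_{p\mid Q_0}\phi_p$, where
$\phi_p$ is a phase modulo $p$. For $1\le i\le t$, let $\Phi_i$ be bounded by
$1$ and have a period $Q_i\le B^{1/2}$ coprime to $Q_0$. Then
\[
\sum_{|a|\le B}\Phi_0(a)\Phi_1(a)\cdots\Phi_t(a)\ll_tB^{1-2^{-t-5}}.
\]
\end{lemma}

\begin{proof}
Replace $a$ by $a+Q_1h_1+\cdots+Q_th_t$ and average over $1\le h_i\le Q_0$.
This changes the sum by $O_t(B^{3/4})$. For fixed $a$, the factor $\Phi_i$ does
not depend on $h_i$. By $t$ applications of the Cauchy--Schwarz inequality, the
$2^t$-th power of the modulus of the average over the $h_i$ is at most
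\[
Q_0^{-t-1}\sum_{b,b_1,\dots,b_t\bmod Q_0}
\Delta_{b_1}\cdots\Delta_{b_t}\Phi_0(b),
\]
where $\Delta_{b'}\Phi(b)$ is $\Phi(b+b')$ times the conjugate of $\Phi(b)$.
This is the product over $p\mid Q_0$ of the corresponding averages for
$\phi_p$.

Suppose that a rational function $R$ has at least one, and fewer than $p$,
poles in $\overline{\mathbb F}_p$, and let $b'\in\mathbb F_p^*$. There is a
pole $\xi$ such that $\xi+b'$ is not a pole, and then $\xi$ is a pole of
$R(X+b')-R(X)$. So if $p\nmid b_1\cdots b_t$, the $t$-fold difference of $U/P$
has a pole of order less than $p$. Weil's bound for rational functions (see
\cite{MM}) shows that the sum over $b\bmod p$ is then $O_t(\sqrt p)$. The
average for $\phi_p$ is thus at most $t/p+O_t(p^{-1/2})\le p^{-1/4}$. The
product is at most $B^{-1/32}$, and the lemma follows.
\end{proof}

We now reach a single short variable $p$ by taking a high power, in the manner
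of Karatsuba \cite{Kar}. The sorting into arcs below plays the role of the
sorting into residue classes in \cite[Lemma 3.2]{Lee}.

\begin{lemma}\label{key}
Fix $A\ge1$. Let $B$ be large and $(\log B)^9\le N\le B^{1/10}$. For each $p$
in a set $\cP\subset(N,2N]$, let $\phi_p$ be a phase modulo $p$ and let $\xi_p$
be real. Then, for some $c'=c'(g,A)>0$,
\[
\sum_{|a|\le B}\ \max_{u\in\ZZ,\ |u|\le B^A}
\Big|\sum_{p\in\cP}\phi_p(a)e(u\xi_p)\Big|\ll_ABN^{1-c'}.
\]
\end{lemma}

\begin{proof}
Let $l$ be least with $N^l\ge B^{2A+6}$. Then $N^l\le B^{2A+7}$ and
$2l\le N^{1/8}$. For $\mathbf p\in\cP^l$ put
$\phi_{\mathbf p}=\prod\phi_{p_i}$ and $\xi_{\mathbf p}=\sum\xi_{p_i}$. Divide
$\mathbb R/\ZZ$ into $\lceil B^{A+1}\rceil$ equal arcs $I$. On each arc,
$e(u\xi)$ is constant up to $O(1/B)$. If $\Sigma(a)$ denotes the maximum in the
statement, it follows that
\begin{equation}\label{arcs}
\Sigma(a)^l\le\sum_I\Big|\sum_{\xi_{\mathbf p}\in I}\phi_{\mathbf p}(a)\Big|
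+O(N^l/B).
\end{equation}

Call a pair $(\mathbf p,\mathbf p')$ \emph{degenerate} if fewer than $l/2$
primes occur exactly once among its $2l$ entries. Such a pair contains at most
$5l/4$ distinct primes. So there are at most $N^{5l/4}(2l)^{2l}\le N^{3l/2}$
degenerate pairs.

In any other pair, the primes occurring once have product at least $B$, so some
of them have product $Q_0\in[B^{1/8},B^{1/4}]$. The remaining distinct primes
have product $B^{O_A(1)}$. They can be grouped into $O_A(1)$ blocks, each with
product at most $B^{1/2}$. By Lemma \ref{vdc}, the inner product of
$\phi_{\mathbf p}$ and $\phi_{\mathbf p'}$ over $|a|\le B$ is
$O(B^{1-2\lambda})$, where $\lambda=\lambda(A)\in(0,1)$.

Suppose that the arc $I$ contains $n_I$ tuples and $d_I$ degenerate pairs. The
Cauchy--Schwarz inequality, applied to each arc separately in \eqref{arcs},
gives
\begin{align*}
\frac1B\sum_{|a|\le B}\Sigma(a)^l
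&\ll\sum_I\big(n_IB^{-\lambda}+\sqrt{d_I}\big)+\frac{N^l}B\\
&\ll N^lB^{-\lambda}+\big(B^{A+1}N^{3l/2}\big)^{1/2}\ll N^lB^{-\lambda}.
\end{align*}
Since $B^{1/l}\ge N^{1/(2A+7)}$, H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bilinear}]
We first show that, for some $c'>0$, all $1\le h\le N$ and all
$\cP'\subset\cP$,
\begin{equation}\label{weyl}
\sum_{(m,v)}\ \max_{\substack{n\equiv v\ (m)\\|n|\le M^{A+2}}}
\bigg|\sum_{p\in\cP',\ p\nmid m}
e\Big(\frac{h(r_p-n)\overline{km}}p\Big)\bigg|\ll MN^{1-c'}.
\end{equation}
Let $f$ have degree $g'$ and leading coefficient $f_0$. Suppose first that
$g'\ge2$. Let $\vartheta$ be $f_0$ times a root of $f$, and let
$1,\omega_2,\dots,\omega_{g'}$ be a basis of the ring of integers $\mathcal O$
of $\QQ(\vartheta)$. The pairs $(m,v)$ give distinct ideals
$\mathfrak a=(m,\vartheta-f_0v)$, with $\mathcal O/\mathfrak a\cong\ZZ/m\ZZ$.
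In particular there are $O(M)$ pairs.

We treat one ideal class at a time, and fix an integral ideal $\mathfrak b$ in
the inverse class. By the unit theorem, $\mathfrak{ab}$ has a generator
$a+\zeta$, with $a\in\ZZ$ and $\zeta\in\sum_{i\ge2}\ZZ\omega_i$, whose
coordinates are bounded by $B=KM^{1/g'}$ for a constant $K\ge1$. The pair
$(a,\zeta)$ determines $(m,v)$. Let $P(X)$ be the norm of $X+\zeta$. Then
$P(a)=\lambda m$, where $|\lambda|$ is the norm of $\mathfrak b$; we fix the
sign of $\lambda$ too. Only $O(B^{g'-2})$ values of $\zeta$ lie in a proper
subfield, and they contribute $O(MN/B)$ to \eqref{weyl}.

Fix any other $\zeta$, and let $\Delta\ne0$ be the discriminant of $P$. Since
$\Delta\mathcal O\subset\ZZ[\zeta]$, we have $\Delta\vartheta=U(-\zeta)$ with
$U\in\ZZ[X]$ and $\deg U<g'$. Both $\Delta$ and, by Lagrange interpolation at
the conjugates of $-\zeta$, the coefficients of $U$ are at most $B^{O(1)}$ in
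size. As $-\zeta\equiv a\pmod{\mathfrak a}$, each $n$ in \eqref{weyl} satisfies
\[
\Delta f_0n=U(a)+mu,\qquad u\in\ZZ,\quad|u|\le B^{O_A(1)}.
\]
Discard the $O(\log M)$ primes dividing $\Delta f_0\lambda$. For the others,
$p\nmid m$ is equivalent to $p\nmid P(a)$, and in that case
\[
h(r_p-n)\overline{km}\equiv h\,\overline{k\Delta f_0}\,
\Big(\lambda\big(\Delta f_0r_p-U(a)\big)\overline{P(a)}-u\Big)\pmod p.
\]
The polynomial $\Delta f_0r_p-U(X)$ is nonzero modulo $p$. Otherwise
$f_0r_p-\vartheta\in p\mathcal O$, which is impossible for large $p$ because
$\vartheta\notin\QQ$. So the summand in \eqref{weyl} is $\phi_p(a)e(u\xi_p)$,
with a phase $\phi_p$ and a number $\xi_p$ that do not depend on $a$ or $u$.
Apply Lemma \ref{key} and sum over the $O(B^{g'-1})$ values of $\zeta$ to
obtain \eqref{weyl}. If $g'=1$, the same argument applies with $a=m$, $B=M$,
$P(X)=X$, $\Delta=\lambda=1$ and $U=-f(0)$. The numerator is then $f(r_p)$,
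which is nonzero modulo $p$ by hypothesis.

Let $n_0$ be the least positive element of $\fc\cap(v\bmod m)$, and let
$n_1=n_0+kmJ$ be its least element exceeding $x$. Counting the $j\in[0,J)$ with
$j\equiv(r_p-n_0)\overline{km}\pmod p$, we find that the remainder in the
proposition equals
\[
\Big\{\frac{(r_p-n_1)\overline{km}}p\Big\}
-\Big\{\frac{(r_p-n_0)\overline{km}}p\Big\}+O(1/N).
\]
The inequalities of Koksma and Erd\H os--Tur\'an give
\[
\sum_{p\in\cP'}\big(\{t_p\}-\tfrac12\big)
\ll1+\sum_{h\le N}\frac1h\Big|\sum_{p\in\cP'}e(ht_p)\Big|
\]
for any real $t_p$. So \eqref{weyl} gives the bound $O(MN^{1-c'}\log N)$ for
each fixed interval $\cJ$. To take the maximum, divide $(N,2N]$ into
$\lceil N^{c'/2}\rceil$ equal parts. Every subinterval is a union of parts,
apart from $O(N^{1-c'/2})$ integers. The proposition follows with $c_1=c'/3$.
\end{proof}

\section{Lower bound}\label{sec:lower}

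We first bound $H_F$ from below in terms of $S(y)$, and then bound $S(y)$ from
below for reducible $F$.

\begin{proposition}\label{lower}
There is $c=c(F)>0$ such that, for $y\le x^{1+c}$,
\[
H_F(x,y,z)-H_F((1-\delta)x,y,z)\gg\frac{xS(y)}{\log y}.
\]
\end{proposition}

\begin{proof}
Put $\cI=((1-\delta)x,x]$ and $w=y^{c_3}$, with $c_3$ sufficiently small. We
have $\eta\le S(y)\ll\log y$ by Lemma \ref{growth}(i). So the case $z=yw$
implies the result for larger $z$, and we assume that $z\le yw$. Let $a$ run
over the integers with $a\le w^{K_1}$ and $P^+(a)\le w$. By Lemmas
\ref{growth}(i) and \ref{class}(i),
\begin{equation}\label{asum}
\sum_a\PP(A_w=a)L(a)\gg S(y).
\end{equation}
For $1\le b\le Y$ and $\nu\in\{1,2\}$, we apply \eqref{pit} to each component
of $\sL(a)$ to get
\begin{equation}\label{qsum}
\sum_{\log(y/(bq^\nu))\in\sL(a)}\frac{\rho_j(q)}q\gg\frac{L(a)}{\log y}.
\end{equation}
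Every prime in this sum lies in $[y^{1/3},z]$.

Suppose first that $x\ge y^{K_2}$, where $K_2=4(\kappa+2)K_0$. The sets
$\cA(aq^{\alpha_1},z)$ with $\log(y/q)\in\sL(a)$ are disjoint, and $F(n)$ has a
divisor in $(y,z]$ for each of their elements. By Lemma \ref{sieve}(ii), each
set contains $\gg x\PP(A_w=a)\rho_1(q)/q$ integers of $\cI$. The result follows
from \eqref{qsum} and \eqref{asum}.

Now let $x<y^{K_2}$. To each $a$ we attach a family of residue classes $\fm$.
Each class forces $m\mid F(n)$ for an integer $m$ with $\log(y/m)\in\sL(a)$.
\begin{itemize}
\item If $\deg G\ge2$, choose $i,j$ so that $F_i$ is nonlinear or $i\ne j$. For
each $p\in(Y^{1/2},Y]$ with $\rho_j(p)>0$, fix a root $r_p$ of $F_j$. These
primes have $\sum1/p\gg1$. Take $m=pq$ and $\fm=(v\bmod q)\cap(r_p\bmod p)$,
where $v$ is any root of $F_i$ modulo $q$.
\item If $\deg G=1$, then $\alpha_1\ge2$. Take $m=q^2$, and let $\fm$ be the
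root of $F_1$ modulo $q$.
\end{itemize}
Consider $\sum_a\sum_{\fm}\#(\cI\cap\fm\cap\cA(a,w))$. Each $n$ counted has a
divisor of $F(n)$ in $(y,z]$. It is counted $O(1)$ times, since $a=A_w(n)$ and
$F(n)$ has $O(1)$ prime factors above $w$. Insert the minorant $\theta^-$ of
Lemma \ref{sieve}(i). By \eqref{qsum} and \eqref{asum}, the main term is
$\gg xS(y)/\log y\gg x(\log x)^{-C-1}$.

To bound the remainder, fix $a$, a component of $\sL(a)$ and a class $\fc$
occurring in $\theta^-$. This costs a factor $w^{O(1)}$, with an exponent
independent of $c_3$. If $\deg G=1$, there remain at most $\sqrt z$ terms, each
$O(1)$. Otherwise, split the range of $p$ dyadically, and apply Proposition
\ref{bilinear} at both ends of $\cI$ with $f=F_i$, $M=z/N$ and $A=2K_2$. The
sum over $\fm$ is $\ll zY^{-c_1/2}$. Put $c=c_1c_2/3$. If $c_3$ is small
enough, the total remainder in both cases is $\ll y^{1-c}\le x^{1-c^2}$, which
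is negligible.
\end{proof}

\begin{lemma}\label{Slower}
If $\kappa\ge2$, then $S(y)\gg h_F(y,z)\log y$.
\end{lemma}

\begin{proof}
Since $S(y)$ increases with $\eta$, and $h_F=1$ for $\beta\le\beta_0$, we may
assume that $\beta\ge\beta_0$. Put
\[
\varpi=\frac1{1+s(1-s)\sqrt T},\qquad \mu=(\gamma'(s)-1-\beta)T,\qquad
\ell=K+\varpi\sqrt T,
\]
with $K$ a large constant. Then $\mu=0$ if $s<1$, and $\mu\le0$ if $s=1$. Let
$\cJ=[\mu,\mu+\ell]$ if $s\le1/2$, and $\cJ=[\mu-\ell,\mu]$ otherwise. Write
$Z=Z_y$. For $Z\in\cJ$ we have $e^{-sZ}\min(1,e^Z)\gg1$. By \eqref{tilt}, it
therefore suffices to show that, with $\PP_s$-probability $\gg\varpi$,
\begin{equation}\label{goal}
Z\in\cJ\quad\text{and}\quad L(A_y)\gg\min(\eta\tau(A_y),\log y).
\end{equation}

Put $w=\eta^{-2}$, so that $\log w\asymp T$. Let $\mathcal B$ be the event that
$A_w\le1/(3\eta)$ and $\tau(A_w)\le e^{\sqrt T}$. Then $\PP_s(\mathcal B)\gg1$.
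Indeed, for small fixed $\lambda>0$, Markov's inequality gives
$A_{w^\lambda}\le w^{1/3}$ with probability at least $1/2$. Independently,
$A_w=A_{w^\lambda}$ with probability $\gg1$. The bound on $\tau(A_w)$ fails
with probability $o(1)$, since $\EE_s\tau(A_w)\ll T^{O(1)}$.

For each value of $A_w$ allowed by $\mathcal B$, the interval $\cJ$ lies within
$O(\sqrt T)$ of the conditional mean of $Z$. The implied constant does not
depend on $K$ once $y$ is large. So for $K$ large enough, Lemma \ref{BE} gives
\[
\PP_s(\mathcal B,\ Z\in\cJ)\gg\ell/\sqrt T\asymp\varpi.
\]

Put $y_i=y^{e^{-i}}$ and $\tau_i=\tau(A_y/A_{y_i})$, for those $i\ge0$ with
$y_i>w$. Since $\gamma'(0)\ge\log3$, we can fix a small $t>0$ with
$\gamma'(-t)\ge1.07$. By \eqref{moments} and convexity,
$\EE_s\tau_i^{-t}\asymp e^{i(\gamma(s-t)-\gamma(s))}\le e^{-1.07ti}$. Hence
\[
\PP_s\big(\tau_i<e^{1.05i-K'}\big)\ll e^{-tK'-0.02ti}.
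\]
For $i\le T/2$, the further condition $Z\in\cJ$ multiplies this bound by
$O(\varpi)$, by Lemma \ref{BE} for the primes up to $y_i$. The indices $i>T/2$
contribute $o(\varpi)$ in total. Also, the probability that $\nu_p>\kappa$ for
some $p\in(w,y]$ is $O(1/w)=o(\varpi)$. So for a large constant $K'$, the event
\[
\mathcal G=\mathcal B\cap\big\{Z\in\cJ,\ \ \tau_i\ge e^{1.05i-K'}\text{ for all
}i,\ \ \nu_p\le\kappa\text{ for }w<p\le y\big\}
\]
has $\PP_s(\mathcal G)\gg\varpi$.

Choose two divisors $d,d'$ of $A_y$ uniformly and independently. Let $\Pi$ be
the probability, given $A_y$, that $|\log(d/d')|\le\eta$. The Cauchy--Schwarz
inequality, applied to the sum of the indicators of the intervals that make up
$\sL(A_y)$, gives $L(A_y)\ge\eta/\Pi$.

Write $d/d'=\prod p^{b_p}$ and $U_i=\sum_{p\le y_i}b_p\log p$. The pairs
$(\nu_p,b_p)$ are independent. Let $\mathcal C_i$ be the event that
$|U_i|\le\eta$ and $b_p\ne0$ for some $p\in(\max(w,y_{i+1}),y_i]$. On
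$\mathcal B$, the logarithms of distinct divisors of $A_w$ differ by more than
$\eta$. Given $A_y$, the probability that $b_p=0$ for all $p>y_i$ is
$1/\tau_i$. Considering the largest $p$ with $b_p\ne0$, we find that on
$\mathcal G$
\begin{equation}\label{Pi}
\Pi\le\frac1{\tau(A_y)}+\sum_ie^{K'-1.05i}\,\PP_s(\mathcal C_i\mid A_y).
\end{equation}
Now compare an outcome having $1\le\nu_p\le\kappa$ with the outcome in which
$\nu_p$ is changed to $0$. This gives
\[
\PP_s(\mathcal C_i\cap\mathcal G)\ll\sum_{0<|b|\le\kappa}\
\sum_{\max(w,y_{i+1})<p\le y_i}\frac1p\,
\PP_s\big(|U_i+b\log p|\le\eta,\ Z\in\cJ'\big),
\]
where $\cJ'$ is $\cJ$ enlarged by $\log(\kappa+1)$ at each end. Take the sum
over $p$ inside the expectation. As $p>\eta^{-2}$, the Brun--Titchmarsh
inequality and Lemma \ref{BE} bound the right side by
$O(\varpi\eta e^i/\log y)$. The sum over $i$ in \eqref{Pi} therefore has mean
$O(\eta/\log y)$ on $\mathcal G$. So $\Pi\ll1/\tau(A_y)+\eta/\log y$ on at least
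half of $\mathcal G$, which proves \eqref{goal}.
\end{proof}

\section{The upper bound, Part I}\label{sec:upper1}

In this section and the next we assume that $z\le x\log x$. Call a divisor $d$
of $F(n)$ \emph{special} if $(d,F_j(n))>x^{9/10}$ for some linear $F_j$, and
\emph{ordinary} otherwise.

\begin{proposition}\label{upper}
The number of $n\le x$ for which $F(n)$ has an ordinary divisor in $(y,z]$ is
\[
\ll\frac{xS(y)}{\log y}+\frac{\min(1,\eta)\,z}{(\log y)^{1-\delta/2}}.
\]
\end{proposition}

\subsection{Regular integers and marked integers}
Let $\eps=\eps(F,\delta)>0$ be small, and put
\[
V_i=\exp\big((\log y)^{i\eps}\big),\qquad N_0=\max(V_3,e^\eta).
\]
Let $\sW$ be the set of numbers $W=y^{2^{-i}}$, $i\ge0$, with $W^2>N_0$. Call
$n\le x$ \emph{regular} if $F(n)\ne0$, if $p^2\nmid G(n)$ for all
$p\in(V_1,\sqrt z]$, and if $A_{V_1^2}(n)\le V_2$.

The second condition fails for $O(x/V_1+\sqrt z)$ integers. If the third fails,
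then $A_{V_1^2}(n)$ has a divisor in $(V_2,V_1^2V_2]$. By Rankin's trick and
Lemma \ref{class}(ii), the number of such $n$ is
\[
\ll xV_2^{-1/\log V_1}\,\EE\,\tau(A_{V_1^2})A_{V_1^2}^{1/\log V_1}
\ll xe^{-(\log y)^\eps}(\log y)^\kappa.
\]
So there are $O(x(\log y)^{-C-1})$ irregular $n\le x$. Since $S(y)\ge\eta$, we
may ignore them.

The following decomposition goes back to Erd\H os \cite{Er}. Part (iii) is a
bound of Nair--Tenenbaum type \cite{NT}. For $V_2\le R\le y$, put
$w_i=R^{2^{-i}/(4\kappa)}$. Let $\sD(R)$ be the set of pairs $(a,w_i)$,
$i\ge0$, such that
\[
w_i>V_1,\qquad P^+(a)\le w_i^2,\qquad a\le R,\qquad a>R^{1/2}\ \text{ if }i\ge1.
\]

\begin{lemma}\label{decomp}
{\rm(i)} Every regular $n$ lies in $\cA(a,w)$ for some $(a,w)\in\sD(R)$.

{\rm(ii)} For $\Psi\in\sM$ and fixed $K>0$,
\[
\sum_{(a,w)\in\sD(R)}\PP(\cA(a,w))\,\Psi(a)\,e^{K\log R/\log w}
\ll_K\EE\Psi(A_R).
\]

{\rm(iii)} If $x\le y^3$ and $\Psi\in\sM$, then
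$\sum_{n\text{ regular}}\Psi(|F(n)|)\ll x\,\EE\Psi(A_y)$.
\end{lemma}

\begin{proof}
(i) Let $a$ be the largest of the numbers $A_t(n)$, $1\le t\le w_0^2$, that
does not exceed $R$. If $a=A_{w_0^2}(n)$, take $w=w_0$. Otherwise the least
prime factor $q$ of $F(n)/a$ satisfies $q\le w_0^2$ and $A_q(n)>R$. Regularity
gives $q>V_1^2$ and $A_q(n)\le aq^\kappa\le aR^{1/2}$. So $a>R^{1/2}$, and we
take $w=w_i$ with $w_i<q\le w_i^2$.

(ii) Put $u=\log R/\log w_i=4\kappa2^i$. For $i\ge1$, insert the factor
$(a/R^{1/2})^{(2K+2)/\log w_i}\ge1$. By Lemma \ref{class}, the terms with
$w=w_i$ contribute
$\ll e^{-u}\EE\Psi(A_{w_i^2})\ll e^{-u}u^\kappa\EE\Psi(A_R)$. The same bound is
immediate for $i=0$. Now sum over $i$.

(iii) Take $R=y^{1/(4K_0)}$. If $n\in\cA(a,w)$, then $F(n)/a$ has
$O(\log R/\log w)$ prime factors, counted with multiplicity. Hence
$\Psi(|F(n)|)\le\Psi(a)e^{O(\log R/\log w)}$. Now use (i), Lemma
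\ref{sieve}(ii), (ii) and Lemma \ref{class}(i).
\end{proof}

Write $m^*$ for the product of the primes dividing $m$. A \emph{marked integer}
$\fm$ is an integer $m$ with $P^-(m)>V_1$, together with a class $v\bmod m^*$,
subject to the following condition: for each $p^\nu\,\|\,m$ there is $j$ with
$p\mid F_j(v)$ and $\nu\le\alpha_j$. We call $(j,\nu)$ the \emph{colour} of
$p$; there are $\kappa$ colours. We also write $\fm$ for the class
$v\bmod m^*$. If $n$ is regular, then every divisor $m\le z$ of $F(n)$ with
$P^-(m)>V_1$ is marked by the class of $n$.

\begin{lemma}\label{density}
Let $V_1\le w\le w'$, and let $\cJ$ be an interval of length at least
$\min(1,\eta)$. Let $\fm$ run over the marked integers with $m\ge\sqrt y$ and
$\log m\in\cJ$ whose prime factors all lie in $(w,w']\cup(Y,z]$. Then
\[
\sum_{\fm}\frac1{m^*}\ll\frac{|\cJ|}{\log y}\Big(\frac{\log w'}{\log w}\Big)^\kappa.
\]
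\end{lemma}

\begin{proof}
Insert the inequality $\frac12\log y\le\sum_{p^\nu\|m}\nu\log p$. For fixed
$\nu$ and $m/p^\nu$, the sum of $(\log p)/p$ over the possible $p$ is
$O(|\cJ|)$, by the Brun--Titchmarsh inequality. The sum over the marked
integers $m/p^\nu$ is at most $\prod_q(1+\sum_j\alpha_j\rho_j(q)/q)$, taken
over the allowed primes $q$. Apply \eqref{pit}.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}
If $e^\eta>Y$ the bound is trivial, so assume that $N_0\le Y$. Let $n$ be
regular, and let $d\in(y,z]$ be an ordinary divisor of $F(n)$.

\medskip
\emph{Case 1: $d$ has a prime factor in $(N_0,Y]$.}
Let $p$ be the largest such factor, and take $W\in\sW$ with $W<p\le W^2$. Let
$c_1$ be the constant of Proposition \ref{bilinear} for $A=40\kappa$, and put
\begin{equation}\label{Rdef}
R=W^{c_4},\qquad c_4=c_1/(4K_0+4).
\end{equation}
Then $n\in\cA(a,w)$ for some $(a,w)\in\sD(R)$. The integer $m=d/(d,a)$, marked
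by $n$, has the following properties.
\begin{enumerate}
\item[(a)] $\log(y/m)\in\sL(a)$, $(m,a)=1$ and $P^-(m)>w$.
\item[(b)] The largest prime factor $p\le Y$ of $m$ lies in $(W,W^2]$.
\item[(c)] If $m=p^\nu m'$ with $p\nmid m'$, then $(m'^*,F_j(v))\le x^{9/10}$
for every linear $F_j$.
\end{enumerate}
For given $W,a,w$, the number of such $n$ is at most
$\sum_{\fm}\sum_{n\le x,\,n\in\fm}\theta^+(n)$. Here $\fm$ runs over all marked
integers satisfying (a)--(c), and $\theta^+$ is the majorant of $\cA(a,w)$ from
Lemma \ref{sieve}(i).

By Lemma \ref{density}, the main term is
\[
\ll x\,\PP(\cA(a,w))\frac{L(a)}{\log y}\Big(\frac{\log W}{\log w}\Big)^\kappa.
\]
By Lemma \ref{decomp}(ii), its sum over $(a,w)$ is
$\ll xS(R)/\log y\le xS(W^2)/\log y$. Since $e^\eta<W^2\le y$, Lemma
\ref{growth}(ii) bounds the sum over $W$ by $O(xS(y)/\log y)$.

For each class $\fc$ occurring in $\theta^+$, we claim that
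\begin{equation}\label{error}
\sum_{\fm}E(\fc\cap\fm)\ll xRW^{-c_1}(\log y)^{O(1)}.
\end{equation}
The terms with $m'^*\le x^{19/20}$ number at most
$x^{19/20}Y\sum_{\fm}1/m^*\ll xW^{-1}(\log y)^\kappa$.

If there are other terms, then $\log x\asymp\log y$. For these terms, fix the
component of $\sL(a)$ in (a), a dyadic range $(N,2N]$ for $p$, and the colour
$(j_0,\nu)$ of $p$. After splitting into at most $g$ cases, we may also suppose
that each $p$ carries a single root $r_p$ of $F_{j_0}$. By (c), there is a
colour $(j,\nu')$, with $F_j$ nonlinear or $j\ne j_0$, such that the product
$m_1$ of the primes of that colour in $m'$ exceeds $x^{1/(20\kappa)}$. Sort the
terms by the first such colour; this depends only on the marked integer $m'$.

Fix the other primes of $m'$, with their colours and roots. Let $k'$ be their
product, and absorb their class modulo $k'$ into $\fc$. Then
\[
x^{1/(20\kappa)}<m_1\le M:=z/(Nk').
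\]
The modulus of the new class is at most $x^2\le M^{40\kappa}$, and
$(\log M)^{10}\le W\le N\le Y\le M^{1/(10g)}$. Once $m_1$ is also fixed, (a)
and (b) confine $p$ to an interval. If $F_j$ is linear, then $j\ne j_0$, and so
$p\nmid F_j(r_p)$. Proposition \ref{bilinear} with $f=F_j$ therefore bounds the
sum over $m_1$, its roots and $p$ by $O(MN^{1-c_1})=O(zW^{-c_1}/k')$. The sum
of $1/k'$ over all choices is $O((\log y)^\kappa)$. As $\sL(a)$ has at most $R$
components and $z\le x\log x$, this proves \eqref{error}.

The total remainder in Case 1 is thus
\[
\ll x(\log y)^{O(1)}\sum_{W\in\sW}R^{2K_0+2}W^{-c_1}
\ll x(\log y)^{O(1)}V_3^{-c_1/4},
\]
which is negligible.

\medskip
\emph{Case 2: $d$ has no prime factor in $(N_0,Y]$, and $N_0=V_3$.}
Write $d=bm$ with $P^+(b)\le V_1<P^-(m)$. Then $b\le V_2$, so $m\ge\sqrt y$.
The number of $n\le x$ with $b\mid F(n)$ and $n\in\fm$ is at most
$\PP(b\mid A_{V_1})(x+bm)/m^*$. Cover $(y,z]$ by intervals of logarithmic
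length $\min(1,\eta)$, and apply Lemma \ref{density} with $w=V_1$ and $w'=V_3$.
Since $\sum_b\PP(b\mid A_{V_1})\ll(\log V_1)^\kappa$, the total is
\[
\ll\big(\eta x+\min(1,\eta)z\big)(\log y)^{3\kappa\eps-1}.
\]
Lemma \ref{growth}(ii) with $w=V_3$ gives $S(y)\gg\eta(\log y)^{\sigma/2}$. So
the total is acceptable when $\eps$ is small.

\medskip
\emph{Case 3: $d$ has no prime factor in $(N_0,Y]$, and $N_0=e^\eta$.}
Let $m$ be the part of $d$ composed of primes above $Y$, and put
\[
\Lambda(n)=\sum_{V_1<p\le N_0,\ p\mid G(n)}\log p.
\]
By regularity, $\log(y/m)\le\eta+\kappa\Lambda(n)$. If $m<\sqrt y$, then
$\Lambda(n)\gg\log y$. This holds for $O(x\eta/\log y)$ integers, because
$\sum_{n\le x}\Lambda(n)\ll x\eta$. By Lemma \ref{density}, the marked integers
with $m>ye^{-3\eta}$ contribute at most
$\sum_{\fm}(x+m)/m^*\ll(x\eta+z)/\log y$.

Finally, let $m\ge\sqrt y$ and $t\eta\le\log(y/m)<(t+1)\eta$, with an integer
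$t\ge3$. Then $mN_0^2\le y/V_3\le x$. Expanding the square gives
$\sum_{n\le x,\,n\in\fm}\Lambda(n)^2\ll x\eta^2/m^*$. Since we need
$\Lambda(n)\gg t\eta$, each $\fm$ contributes $O(x/(t^2m^*))$. By Lemma
\ref{density}, the sum over $\fm$ and $t$ is $O(x\eta/\log y)$. As
$1\le\eta\le S(y)$, the proof is complete. \qed

\section{The upper bound, Part II}\label{sec:upper2}

It remains to bound $S(y)$ from above and to count special divisors. We write
$h_F$ for $h_F(y,z)$.

\begin{lemma}\label{Supper}
Let $\kappa\ge2$. Then $S(y)/\log y\ll\EE\min(1,e^{Z_y})\ll h_F$. If
$s\ge T^{-1/2}$, then also $\sum_{W\in\sW}\EE\,e^{-|Z_W|}\ll h_F$.
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{growth}(i) and
$L(a)\le\min(\eta\tau(a),\eta+\log a)$. Summing over unit intervals with Lemma
\ref{BE}, we get
\[
\EE_s\min\big(e^{-sZ_y},e^{(1-s)Z_y}\big)\ll\frac1{1+s(1-s)\sqrt T}.
\]
With \eqref{tilt}, this gives the second inequality. For $W\in\sW$ we have
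$\log\log W\gg T$, so in the same way
\[
\EE\,e^{-|Z_W|}\ll\eta^s(\log W)^{\gamma(s)-s}\,\EE_se^{-(1-s)|Z_W|}
\ll\frac{\eta^s(\log W)^{\gamma(s)-s}}{1+(1-s)\sqrt T}.
\]
Since $\gamma(s)-s\ge\beta_0s$, the sum of the right side over $W$ is $O(1/s)$
times its value at $W=y$. Finally, $s+s(1-s)\sqrt T\gg1+s(1-s)\sqrt T$ when
$s\ge T^{-1/2}$.
\end{proof}

\begin{lemma}\label{special}
The number of regular $n$ for which $F(n)$ has a special divisor in $(y,z]$ is
$O(xh_F)$.
\end{lemma}

\begin{proof}
We may assume that $F$ has a linear factor $F_j$, which we fix, and that
$z>x^{9/10}$. Then $\kappa\ge2$ and $x\le y^3$. If $s<T^{-1/2}$, the exponent
in \eqref{hdef} is $O(s^2)$ and $h_F\asymp1$. So let $s\ge T^{-1/2}$. Then
$\beta>\beta_0$, $N_0=V_3$, and
\begin{equation}\label{hlow}
h_F\gg\eta^s(\log y)^{\beta_0s}T^{-1/2}\ge\eta(\log y)^{\beta_0}T^{-1/2}.
\end{equation}
In particular we may assume that $n>x(\log y)^{-C-1}$.

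Suppose first that $Z_W(b)>0$ for some $W\in\sW$, where $b=|F(n)|$. Since
$Z_{W^2}(b)\ge Z_W(b)-\log2$, either $Z_y(b)>0$, or $-\log2<Z_{W'}(b)\le0$ for
some $W'\in\sW$. In both cases
\[
\min(1,e^{Z_y(b)})+2\sum_{W\in\sW}e^{-|Z_W(b)|}\ge1.
\]
Each term is a function of class $\sM$. By Lemmas \ref{decomp}(iii) and
\ref{Supper}, there are $O(xh_F)$ such $n$. From now on we assume that
$Z_W(|F(n)|)\le0$ for every $W\in\sW$.

Write the special divisor as $d=F_j(n)u_1/u_2$ with $(u_1,u_2)=1$. Then
$u_1u_2\mid F(n)$ and $u_1u_2\le x^{1/4}$. For given $u_1,u_2$, the condition
$y<d\le z$ confines $n$ to an interval of length $O(\eta x)$. So the terms with
$P^+(u_1u_2)\le V_3$ contribute
\[
\ll\eta x\sum_{u_1,u_2}\PP(u_1u_2\mid A_{V_3})\le\eta x\,\EE\,\tau(A_{V_3})^2
\ll\eta x(\log y)^{3\eps\gamma(2)}.
\]
By \eqref{hlow}, this is $O(xh_F)$ when $\eps$ is small.

Otherwise $W<P^+(u_1u_2)\le W^2$ for some $W\in\sW$. Define $R$ by
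\eqref{Rdef}, so that $n\in\cA(a,w)$ for some $(a,w)\in\sD(R)$. Split
$\cA(a,w)$ into its intersections $\cA$ with the classes modulo $a$. Cover the
range of $n$ by disjoint intervals $\cI$ of length $\eta x(\log y)^{-C-2}$. On
$\cI\cap\cA$, the number $(F_j(n),a)$ is constant, and $\log F_j(n)$ varies by
at most $\eta$. We have
\[
\frac{u_1}{u_2}=\frac{(d,a)}{(F_j(n),a)}\prod_{p\mid k}p^{b_p},
\qquad 0<|b_p|\le\kappa,
\]
where $k\le x^{1/4}$ is a squarefree divisor of $G(n)$ with $(k,a)=1$,
$P^-(k)>w$ and $W<P^+(k)\le W^2$.

For each of the $\tau(a)$ values of $(d,a)$, the sum $\sum b_p\log p$ lies in a
fixed interval of length $2\eta$. Sum $1/k$ over these $k$, their exponents
$b_p$ and the roots of $G$ modulo $k$, starting with the largest prime. By the
Brun--Titchmarsh inequality, the result is
$\ll(\eta/\log W)(\log W/\log w)^{2\kappa g}$. By Lemma \ref{sieve}(ii), each
root accounts for $O(|\cI|\PP(\cA)/k)$ integers $n$.

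Our assumption on $n$ forces $Z_W(a)\le0$, so that
$\eta\tau(a)/\log W=e^{-|Z_W(a)|}$. The contribution of $W$ is therefore
\[
\ll x\sum_{(a,w)\in\sD(R)}\PP(\cA(a,w))\,e^{-|Z_W(a)|}
\Big(\frac{\log W}{\log w}\Big)^{2\kappa g}\ll x\,\EE\,e^{-|Z_W|},
\]
by Lemmas \ref{decomp}(ii) and \ref{class}(i). Lemma \ref{Supper} bounds the
sum over $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first note that
\begin{equation}\label{Sh}
S(y)\asymp h_F(y,z)\log y.
\end{equation}
For $\kappa\ge2$ this is Lemmas \ref{Slower} and \ref{Supper}. For $\kappa=1$
we may replace $F$ by $F_1$, which changes $S(y)$ by a bounded factor. There
are then no special divisors. Let $x\to\infty$ in Propositions \ref{lower} and
\ref{upper}, and compare with Theorem FQ, to obtain \eqref{Sh}.

Part (ii) now follows from Proposition \ref{lower}. Proposition \ref{upper} and
Lemma \ref{special} give
\[
H_F(x,y,z)\ll xh_F(y,z)+\min(1,\eta)\,z(\log y)^{\delta/2-1}.
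\]
As functions of $\eta$, $L(a)$ is nondecreasing and $L(a)/\eta$ is
nonincreasing. So \eqref{Sh}, \eqref{hdef} and \eqref{ford} give
\[
h_F(y,z)\gg\min(1,\eta)h_F(y,2y)\gg\min(1,\eta)(\log y)^{-\cE}T^{-3/2}.
\]
Under the hypothesis of (i) we have $z\ll x(\log y)^{1-\cE-\delta}$, since
either $z\le x$ or $x<y^2$. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $y\le x^{g/2}$ this follows from Theorem \ref{main} and \eqref{ford}. Let
$y>x^{g/2}$, so that $\log y\asymp\log(x^g/y)\asymp\log x$.

For the upper bound, discard the $n\le x/\log x$, and split the rest into
ranges $(X/2,X]$ with $X\le x$. If $d\in(y,2y]$ divides $F(n)$, then
$|F(n)|/d\in(y_1,\lambda y_1]$, where $y_1\asymp X^g/y$ and $\lambda$ is a
constant. Here $\lambda y_1\le X(\log X)^{1-\cE-\delta/2}$ and
$\log y_1\asymp\log y$. Apply Theorem \ref{main}(i) and sum over $X$.

For the lower bound, take $(1-\frac1{10g})x<n\le x$, so that
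$0.8|F(x)|\le|F(n)|\le|F(x)|$. Put $y_1=|F(x)|/(2y)\le x^{1+c}$. A divisor of
$F(n)$ in $(y_1,\frac32y_1]$ has its complementary divisor in $(y,2y]$. Apply
Theorem \ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{average}]
Define regular integers using the parameters $y=x$ and $z=e^\eta x$. By Lemma
\ref{decomp}(iii),
\[
\int_x^{x^g}H_F(x,t,e^\eta t)\frac{dt}t
\le\sum_{n\text{ regular}}L(|F(n)|)+O\big(x(\log x)^{-C}\big)\ll xS(x).
\]
By \eqref{Sh} and Lemma \ref{class}(i), $h_F(t,e^\eta t)\asymp S(x)/\log x$ for
$x\le t\le x^g$. The theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Er} P. Erd\H os, \emph{On the sum $\sum_{k=1}^xd(f(k))$}, J. London
Math. Soc. \textbf{27} (1952), 7--15.

\bibitem{ES} P. Erd\H os and A. Schinzel, \emph{On the greatest prime factor of
$\prod_{k=1}^xf(k)$}, Acta Arith. \textbf{55} (1990), 191--200.

\bibitem{Ford} K. Ford, \emph{The distribution of integers with a divisor in a
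given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{FQ} K. Ford and G. Qian, \emph{The distribution of divisors of
polynomials}, Mathematika \textbf{66} (2020), 395--415.

\bibitem{HB} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$},
Proc. London Math. Soc. (3) \textbf{82} (2001), 554--596.

\bibitem{Hu} X. Hu, \emph{Large prime factors of irreducible polynomial
values}, preprint (2026); cited after \cite[Remark 1.2]{Lee}.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Kar} A. A. Karatsuba, \emph{Analogues of Kloosterman sums}, Izv. Math.
\textbf{59} (1995), 971--981.

\bibitem{Lee} Y. Lee, \emph{Explicit bounds for large prime factors of values
of irreducible polynomials}, arXiv:2612.42998.

\bibitem{MM} C. J. Moreno and O. Moreno, \emph{Exponential sums and Goppa
codes. I}, Proc. Amer. Math. Soc. \textbf{111} (1991), 523--531.

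\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic
functions}, Acta Math. \textbf{180} (1998), 119--144.

\bibitem{T1} G. Tenenbaum, \emph{Sur une question d'Erd\H os et Schinzel}, in:
A tribute to Paul Erd\H os, Cambridge Univ. Press, 1990, 405--443.

\bibitem{T2} G. Tenenbaum, \emph{Sur une question d'Erd\H os et Schinzel, II},
Invent. Math. \textbf{99} (1990), 215--224.

\end{thebibliography}

\end{document}
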